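\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathcal B}
\newcommand{\Lap}{\mathcal L}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[2]{\medskip\noindent\textbf{$\bullet$ Step #1: #2.}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title{Reachable states of fully nonlinear\\ 1-D parabolic equations of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reachable states of the heat equation with boundary control on a segment are
described by holomorphic extension to a square. For nonlinear equations this description
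fails, and the known results are sufficient conditions for small targets. We give a
necessary and sufficient condition, with no smallness assumption, for every scalar
parabolic equation $\partial_ty=F(x,y,\dots,\partial_x^{2m}y)$ which is analytic in the
unknown and its derivatives. A function on an open interval is the final state of a
solution on each compact subinterval if and only if the Borel transform of its formal
evolution extends holomorphically, above each point, to a regular $4m$-gon. The size of
the polygon is proportional to the distance to the boundary, in a metric determined by the
function itself. We also obtain the optimal Gevrey constant in time for solutions, and the
optimal domain of holomorphy ensuring that a target of any size is reachable.
\end{abstract}

\section{Introduction}

\subsection{Problem setting}
Let $N=2m\ge2$ and write $j^Ny=(y,\partial_xy,\dots,\partial_x^Ny)$. On a segment $J$, we
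consider the boundary control problem
\begin{equation}\label{PE}\tag{PE}
\left\{\begin{aligned}
&\partial_ty=F(x,j^Ny) && -T\le t\le0,\ x\in J,\\
&\partial_x^ky=u_k && -T\le t\le 0,\ x\in\partial J,\ 0\le k<m,\\
&y(-T,x)=y_0(x) && x\in J.
\end{aligned}\right.
\end{equation}
The function $F=F(x,q_0,\dots,q_N)$ is $C^\infty$ on an open set
$\mathcal O\subset\R\times\C^{N+1}$ and holomorphic in $q$. At the real points of
$\mathcal O$, we assume that $F$ is real and that
\[
a(x,q):=(-1)^{m+1}\partial_{q_N}F(x,q)>0 .
\]
No analyticity in $x$ is required. This covers the viscous Burgers, Allen--Cahn,
Kuramoto--Sivashinsky and Cahn--Hilliard equations, the curve shortening flow of graphs,
and the porous medium and thin film equations for positive solutions.

A \emph{state} is a real $C^\infty$ function $g$ on an interval such that
$(x,j^Ng(x))\in\mathcal O$ for all $x$. We say that $g$ is \emph{reachable on $J$} if
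$g|_J=y(0,\cdot)$ for a real $C^\infty$ solution of \eqref{PE}, for some $T>0$, some initial
state $y_0$ and some controls $u_k$. For the heat equation, null controllability makes $T$
and $y_0$ irrelevant, so this is the usual notion. For a nonlinear equation, steering a
prescribed $y_0$ to $g$ involves two problems: deciding whether $g$ lies on a trajectory,
and joining this trajectory. The second one is controllability to trajectories, which is
studied by Carleman estimates \cite{FI}. As stressed in \cite{LR}, these estimates leave the
first one open. It is the subject of this paper.

\subsection{Notations}
Set $\theta=\frac{\pi}{2N}$. For $r\in(0,\infty]$, let
\[
P_r=\{z\in\C\mid \re(\omega z)<r\ \text{ for all $\omega$ such that }\omega^N=\pm i\},
\qquad D_N=P_{\sin\theta}.
\]
Thus $P_r$ is a regular $2N$-gon of inradius $r$, and $P_\infty=\C$. We denote by $\Lambda_N$
the open rhombus with vertices $\pm1$ and $\pm i\tan\theta$. For $N=2$, both $D_N$ and
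$\Lambda_N$ are the square $D=\{|\re z|+|\im z|<1\}$.

Let $g$ be a state on an open interval $I$. There is a unique formal solution
$\sum_kg_k(x)t^k/k!$ of the equation with $g_0=g$. Its coefficients are obtained by
differentiation:
\[
g_{k+1}=\partial_t^k\big|_{t=0}\,F\Big(x,\sum_{l\le k}j^Ng_l\,\frac{t^l}{l!}\Big).
\]
The \emph{Borel transform} of $g$ is the series
\[
\B g(x,z)=\sum_{k\ge0}g_k(x)\frac{z^{Nk}}{(Nk)!}.
\]
We say that $\B g$ \emph{extends} to an open subset of $\R\times\C$ if there is a
$C^\infty$ function $b(x,z)$ on this set, holomorphic in $z$, whose Taylor series at $z=0$
is $\B g$.

The state $g$ also defines the length element $a(x,j^Ng(x))^{-1/N}dx$. For the curve
shortening flow $\partial_ty=y_{xx}/(1+y_x^2)$, it is the arclength of the graph of $g$. Let
$d_g(x)\in(0,\infty]$ be the corresponding distance from $x$ to the ends of $I$, and let
\[
\Sigma_g(I)=\{(x,z)\in I\times\C\mid z\in d_g(x)D_N\}.
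\]
For a segment, $d_g$ and $\Sigma_g$ refer to its interior. Taking this length as the new
space variable preserves our assumptions, and only reparametrizes the functions $g_k$. In
the proofs we may therefore suppose that
\begin{equation}\label{norm}
a(x,j^Ng(x))=1\quad\text{for all }x.
\end{equation}
Then $d_g$ is the Euclidean distance to the ends.

\subsection{Scientific context}
For the heat equation on $[-1,1]$, the problem goes back to Fattorini and Russell
\cite{FR}. Martin, Rosier and Rouchon \cite{MRR} proved that reachable states belong to
$\Hol(D)$, and Dard\'e and Ervedoza \cite{DE} that the functions holomorphic near
$\overline D$ are reachable. With $L^2$ controls, after the work of Hartmann, Kellay and
Tucsnak \cite{HKT}, Orsoni \cite{Or} identified the reachable space as a sum of two Bergman
spaces (see also \cite{KNT}). Hartmann and Orsoni \cite{HO} then showed that this sum is
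the Bergman space of $D$. Strohmaier and Waters \cite{SW} extended the results of
\cite{MRR,DE} to balls.

Much less is known for nonlinear equations. For $\partial_ty=y_{xx}+f(x,y,y_x)$ with $f$
analytic, Laurent and Rosier \cite{LR} reached small targets which are holomorphic on a
large disc. Laurent, Rivas and Rosier \cite{LRR} extended this approach to semilinear
equations of higher order. In order two, the disc was replaced by the square, or by a
slightly larger set, by Ervedoza, Le Balc'h and Tucsnak \cite{ELT} and by Ervedoza and
Tendani-Soler \cite{ET}. The latter work also treats balls.

These nonlinear results concern semilinear equations and small targets, and they ask that
$g$ be holomorphic on a fixed domain. No condition of this kind can be necessary. Indeed,
for every $\kappa>0$, the function $\kappa\tanh(\kappa x)$ is a steady state of
$\partial_ty=y_{xx}+2yy_x$, and it has poles at $\pm i\pi/(2\kappa)$. The idea of this paper
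is to require holomorphy of $\B g$ instead. For the linear heat equation, this transform is
classical in the theory of Borel summability \cite{LMS}.

\subsection{Main results}
Our central result is the following characterization.

\begin{thm}\label{main}
Let $g$ be a state on an open interval $I$. The following assertions are equivalent.
\begin{enumerate}
\item[(i)] $g$ is reachable on every segment $J\subset I$.
\item[(ii)] $\B g$ extends to $\Sigma_g(I)$.
\end{enumerate}
\end{thm}

If the controls act at the ends of $I$, then (ii) is thus necessary however rough they are,
as long as the solution is smooth in the interior. For a fixed segment $J$, the sets
$\Sigma_g(I)$ with $I\supset J$ form a basis of neighborhoods of the compact set
$\overline{\Sigma_g(J)}$. Hence the theorem has the following consequence.

\begin{cor}\label{closed}
Let $g$ be a state defined near a segment $J$. Then $g$ is reachable on some neighborhood of
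$J$ if and only if $\B g$ extends to a neighborhood of $\overline{\Sigma_g(J)}$.
\end{cor}

This describes exactly the final states of the trajectories which continue across
$\partial J$. The trajectories constructed in \cite{LR} are of this kind.

\begin{rmk}\label{linear}
For the model equation $\partial_ty=(-1)^{m+1}\partial_x^Ny$ on $I=(-1,1)$, let $\omega$ run
over the $N$-th roots of $(-1)^{m+1}$, so that $\omega D_N=D_N$. As power series in $z$,
\[
\B g(x,z)=\frac1N\sum_\omega g(x+\omega z),\qquad
g(x+\omega z)=\sum_{j<N}\omega^j\,\partial_z^{-j}\partial_x^j\B g(x,z),
\]
where $\partial_z^{-1}$ is integration from $0$. The union of the polygons
$x+(1-|x|)D_N$ is $\Lambda_N$. So (ii) means that $g\in\Hol(\Lambda_N)$, and for $N=2$ we
recover the two inclusions of \cite{MRR,DE}. On the other hand, a steady state of any
equation has $\B g(x,z)=g(x)$, wherever its complex singularities lie.
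\end{rmk}

The necessity of (ii) comes from a regularity theorem. Gevrey regularity of order $N$ in
time is classical for parabolic equations. What matters here is the constant.

\begin{thm}\label{gevrey}
Let $y$ be a real $C^\infty$ solution of \eqref{PE} with final state $g$. Let $x_0$ be
interior to $J$ and $0<r<d_g(x_0)\sin\theta$. Then $y$ extends to a $C^\infty$ function on a
neighborhood of $(0,x_0)$ in $\R^2$ on which
\[
|\partial_t^k\partial_x^jy|\le C_j\,\frac{(Nk)!}{r^{Nk}}\qquad\text{for all }j,k\ge0 .
\]
\end{thm}

Our last result is a sufficient condition that can be read directly on $g$. Note that
\eqref{norm} holds automatically for semilinear equations with principal part
$(-1)^{m+1}\partial_x^N$.

\begin{thm}\label{holo}
Let $g$ be a state on $J=[-\ell,\ell]$ satisfying \eqref{norm}. Assume that $g$ extends
holomorphically near $\ell\overline{\Lambda_N}$, and that $F$ extends holomorphically, in all
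its variables, near $\{(x,j^Ng(x))\mid x\in\ell\overline{\Lambda_N}\}$. Then $g$ is reachable
on a neighborhood of $J$.
\end{thm}

For instance, every real function holomorphic near $\overline{\Lambda_4}$, whatever its size,
is reachable on $[-1,1]$ for the Kuramoto--Sivashinsky and Cahn--Hilliard equations. By
Remark \ref{linear}, the rhombus cannot be reduced. Applying Theorem \ref{holo} to the model
equation and to rational functions with poles just outside $\overline{\Lambda_N}$ shows in turn
that $\sin\theta$ is optimal in Theorem \ref{gevrey}.

\begin{rmk}
Two questions are not treated here. We do not identify the behavior of $\B g$ on
$\partial\Sigma_g$ which corresponds to a given Sobolev class of controls, as \cite{Or,HO} do
for the heat equation. Nor do we prove controllability to trajectories. Where the latter is
known, it combines with our results. For example, it holds globally for
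$\partial_ty=y_{xx}+f(x,y,y_x)$ with $f$ globally Lipschitz \cite{FI,IY}. Used on a larger
segment, with a control supported outside $J$, it shows that the states of Corollary
\ref{closed} are then reached on $J$ from every smooth $y_0$ and in every time $T>0$.
\end{rmk}

To prove Theorem \ref{gevrey}, we extend $y$ to complex times by running the nonlinear flow
along rays of angle $\pm\theta$. The $\bar\partial$-derivative of this extension solves the
\emph{linearized} equation, which is why the size of $y$ plays no role. To prove sufficiency,
we sum the formal solution and remove the flat error with a right inverse of the backward
operator. The two arguments lead to the same constant $\sin\theta$.

Section \ref{s2} collects three lemmas on Gevrey functions. Theorem \ref{gevrey} is proved in
Section \ref{s3}, and Theorems \ref{main} and \ref{holo} in Section \ref{s4}.

\section{Gevrey functions and polygons}\label{s2}

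For a smooth function $u$ on an interval $E$ containing $0$ in its interior, and $r>0$, we set
\[
|u|_{r}=\sup_{k\ge0,\ t\in E}\frac{r^{Nk}}{(Nk)!}\,|u^{(k)}(t)|.
\]
By a \emph{cutoff} we mean a real compactly supported function $\chi(t)$, of Gevrey order
$3/2$, equal to $1$ near $0$. It satisfies $|\chi|_r<\infty$ for all $r$. We write
$\widehat u(\tau)=\int_\R e^{-it\tau}u\,dt$ and $\Lap u(p)=\int_0^\infty e^{-pt}u\,dt$. Choosing
$j$ elements in each of $N$ blocks of size $k$ shows that
\begin{equation}\label{binom}
\binom kj^N\le\binom{Nk}{Nj}.
\end{equation}

We first check that composition with a holomorphic function does not decrease $r$. The
counting argument is in the spirit of \cite{Be}.

\begin{lemma}\label{comp}
Let $u=(u_1,\dots,u_n)$ with $|u_i|_r\le L$. Let $H$ be holomorphic and bounded by $M$ on the
union of the polydiscs of radius $\gamma$ centered at the points $u(t)$. Then
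$|H\circ u|_r\le M(1+\beta e^\beta)$, where $\beta=nL/\gamma$.
\end{lemma}

\begin{proof}
Let $M_k=(Nk)!/k!$. By \eqref{binom}, the sequence $M_k/k!$ is supermultiplicative. If
$k_1+\dots+k_l=k$ with all $k_i\ge1$, then $k_1!\cdots k_l!\le(k-l+1)!$, and there are
$\binom{k-1}{l-1}$ such decompositions. Hence
\[
\sum_{k_1+\dots+k_l=k}M_{k_1}\cdots M_{k_l}\le\frac{M_k}{k!}\binom{k-1}{l-1}(k-l+1)!
\le\frac{M_k}{(l-1)!}.
\]
The Taylor series of $H$ at $u(t)$ is majorized by $M\sum_l\gamma^{-l}(w_1+\dots+w_n)^l$. So,
for $k\ge1$, the $k$-th Taylor coefficient of $H\circ u$ at $t$ is at most
$MM_kr^{-Nk}\sum_{l\ge1}\beta^l/(l-1)!$ in modulus.
\end{proof}

\begin{lemma}\label{fourier}
Let $\chi$ be a cutoff supported in $E$, and $|u|_r\le1$. Then
\[
|\widehat{\chi u}(\tau)|\le C(1+|\tau|)e^{-r|\tau|^{1/N}}\qquad(\tau\in\R).
\]
If all derivatives of $u$ vanish at $0$, then also
$|\Lap(\chi u)(p)|\le C(1+|p|)e^{-r|p|^{1/N}}$ for $\re p\ge0$. The constant depends only on
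$N$, $\chi$ and an upper bound for $r$.
\end{lemma}

\begin{proof}
The Leibniz formula and \eqref{binom} give $|\chi u|_r\le2|\chi|_{2r}$. After $k$ integrations
by parts, both transforms are bounded by $C(Nk)!\,R^{-Nk}$, with $R=r|\tau|^{1/N}$ or
$R=r|p|^{1/N}$. Choose $k$ such that $Nk\le R<Nk+N$ and use the Stirling formula.
\end{proof}

The polygons appear through the next lemma. It is a form of the Borel theorem with sharp
constant, a question which goes back to Mityagin \cite{Mi}. For $N=2$, its link with the square
is developed in \cite{DL}.

\begin{lemma}\label{borel}
\begin{enumerate}
\item[(a)] If $|u|_r<\infty$, then $\sum_ku^{(k)}(0)z^{Nk}/(Nk)!$ is the Taylor series of a
function $b\in\Hol(P_r)$.
\item[(b)] If $b$ is holomorphic near $\overline{P_r}$, there is $u\in C^\infty(\R)$ such that
$u^{(k)}(0)=b^{(Nk)}(0)$ for all $k$ and $|u|_r\le C\sup_{P_r}|b|$.
\end{enumerate}
Both constructions are linear and continuous, so they preserve smooth dependence on a parameter.
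\end{lemma}

\begin{proof}
(a) By Lemma \ref{fourier}, the integral
\[
b(z)=\frac1{2\pi N}\int_\R\ \sum_{\omega^N=i\operatorname{sgn}\tau}
e^{\omega z|\tau|^{1/N}}\,\widehat{\chi u}(\tau)\,d\tau
\]
converges locally uniformly in $P_r$. Its $n$-th derivative at $0$ vanishes unless $n=Nk$, and
is then equal to $\frac1{2\pi}\int(i\tau)^k\widehat{\chi u}\,d\tau=u^{(k)}(0)$.

(b) Let $\Gamma_\omega$ be the side of $P_r$ on which $\re(\omega\zeta)=r$. For
$\zeta\in\Gamma_\omega$ and $z\in P_r$, we have
$(\zeta-z)^{-1}=\omega\int_0^\infty e^{\omega(z-\zeta)R}dR$. The Cauchy formula becomes
\[
b(z)=\sum_{\omega^N=\pm i}\int_0^\infty e^{\omega zR}\beta_\omega(R)\,dR,\qquad
\beta_\omega(R)=\frac{\omega}{2i\pi}\int_{\Gamma_\omega}b(\zeta)e^{-\omega\zeta R}\,d\zeta,
\]
with $|\beta_\omega(R)|\le Ce^{-rR}\sup_{P_r}|b|$. Since $\omega^N$ is imaginary, the function
$u(t)=\sum_\omega\int_0^\infty e^{t(\omega R)^N}\beta_\omega(R)\,dR$ has the required properties.
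\end{proof}

\section{Proof of Theorem \ref{gevrey}}\label{s3}

Assume \eqref{norm}. Write $r=(1-\varepsilon)d\sin\theta$ with $0<\varepsilon<1$ and
$d<d_g(x_0)$. Let $J'$ be a segment, interior to $J$, which contains $[x_0-d,x_0+d]$ in its
interior. The proof has four steps.

\step{1}{transfer to a circle}
Identify the ends of $J$ to obtain a circle $\T$. Let $\psi$ be a smooth real function,
supported in the interior of $J$ and equal to $1$ near $J'$. For $x\in\T$ and small
$q\in\C^{N+1}$, set
\[
G(x,q)=\psi(x)F(x,j^Ng(x)+q)+(1-\psi(x))(-1)^{m+1}q_N .
\]
This function is smooth, holomorphic in $q$, and $\partial_{q_N}G(x,0)=(-1)^{m+1}$. We need a
standard local existence result. We recall its proof, which uses the parameter trick of
Angenent \cite{An}.

\begin{lemma}\label{local}
Let $|\vartheta|<\pi/2$, and let $h(s,x)$ and $w_0(\sigma,x)$ be smooth, with $w_0(0,\cdot)=0$.
For some $\delta>0$, the problem
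\[
\partial_sW=e^{i\vartheta}G(x,j^NW)+h,\qquad W|_{s=0}=w_0(\sigma,\cdot)
\]
has a solution $W(\sigma,s,x)$ which is $C^\infty$ on $[-\delta,\delta]\times[0,\delta]\times\T$.
\end{lemma}

\begin{proof}
Let $G_1=G-G(\cdot,0)$, $k=m+1$ and $H^k=H^k(\T)$. If $W$ belongs to
$Z=H^1(0,1;H^k)\cap L^2(0,1;H^{k+N})$, the components of $j^NW$ lie in the Banach algebra
$L^\infty((0,1)\times\T)\cap L^2(0,1;H^k)$. Hence
$W\mapsto(\partial_sW-e^{i\vartheta}G_1(x,j^NW),W|_{s=0})$ is smooth from a neighborhood of $0$
in $Z$ to $L^2(0,1;H^k)\times H^{k+m}$. Its differential at $0$ is a linear parabolic Cauchy
problem with constant principal part, so it is an isomorphism. The source
$e^{i\vartheta}G(x,0)+h$ becomes small in $L^2(0,1;H^k)$ once it is smoothly truncated outside a
short time interval. The implicit function theorem then gives a solution which is smooth in
$\sigma$. Add a translation in $x$ of $G$, $h$ and $w_0$ as a second parameter. By local
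uniqueness, the solution is smooth in $(\sigma,x)$. The equation gives smoothness in $s$.
\end{proof}

For small $t\le0$, the function $w=\psi(y-g)$ satisfies
\begin{equation}\label{weq}
\partial_tw=G(x,j^Nw)+h,\qquad w(0,\cdot)=0,\qquad h=0\ \text{ for }x\in J',
\end{equation}
with $h$ smooth. Extend $h$ smoothly to $t>0$, still vanishing on $J'$, and extend $w$ by Lemma
\ref{local}. The equation determines all derivatives at $t=0$. So $w$ is smooth and satisfies
\eqref{weq} on both sides of $t=0$. Since $y=g+w$ on $J'$, it is enough to estimate $w$.

\step{2}{extension to complex times}
Let $W^\pm(\sigma,s,x)$ be given by Lemma \ref{local} for
\[
\partial_sW^\pm=e^{\pm i\theta}G(x,j^NW^\pm),\qquad W^\pm|_{s=0}=w(\sigma,\cdot),
\]
and define $\widetilde w(\sigma+se^{\pm i\theta},x)=W^\pm(\sigma,s,x)$. This extends $w$ to
complex $t$ near $0$. The extension is continuous, and smooth on each closed half disc. With
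$\bar\partial=\partial/\partial\bar t$, we have
\[
V:=\partial_\sigma W^\pm-e^{\mp i\theta}\partial_sW^\pm=(1-e^{\mp2i\theta})\,\bar\partial\widetilde w .
\]
Both $\partial_\sigma W^\pm$ and $\partial_sW^\pm$ solve the linearized equation, which is
$\C$-linear because $G$ is holomorphic in $q$. With \eqref{weq}, this yields
\begin{equation}\label{Veq}
\partial_sV=e^{\pm i\theta}\sum_{j=0}^N\partial_{q_j}G(x,j^NW^\pm)\,\partial_x^jV,\qquad
V|_{s=0}=h(\sigma,\cdot).
\end{equation}
The leading coefficient in the sum is $(-1)^{m+1}\widetilde a$, where $\widetilde a=1+O(\delta)$.

\step{3}{decay of $\bar\partial\widetilde w$}
The initial value in \eqref{Veq} vanishes on $J'$. We exploit this by the exponential weight
method of Davies; see \cite{BD} for sharp constants in real time. The choice of the angle
$\theta$ enters through the following inequality.

\begin{lemma}\label{symbol}
For all $\xi,\beta\in\R$, we have
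$\re\big(e^{\pm i\theta}(\xi+i\beta)^N\big)\ge-|\beta|^N(\sin\theta)^{1-N}$.
\end{lemma}

\begin{proof}
The case $\beta=0$ is clear. Since $N$ is even, we may assume $\beta>0$. The left side is a
polynomial in $\xi$ with leading coefficient $\cos\theta>0$, so it attains its minimum. At such a
point write $\xi+i\beta=\beta e^{i\phi}/\sin\phi$ with $0<\phi<\pi$. The derivative vanishes, which
means that $\cos((N-1)\phi\pm\theta)=0$. Hence $|\cos(N\phi\pm\theta)|=\sin\phi$, and the minimum is
at least $-\beta^N(\sin\phi)^{1-N}$. Moreover, the positive numbers $(N-1)\phi$ and
$(N-1)(\pi-\phi)$ are congruent modulo $\pi$ to $\frac\pi2-\theta$ or $\frac\pi2+\theta$. So both
are at least $\frac\pi2-\theta=(N-1)\theta$, and $\sin\phi\ge\sin\theta$.
\end{proof}

Choose a real $\varphi\in C^\infty(\T)$, supported in $J'$, with $|\varphi'|\le1$ and $\varphi=d$
on a segment $B$ centered at $x_0$. For $\mu\ge0$, the function $U=e^{\mu\varphi}V$ solves
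$\partial_sU+L_\mu U=0$, where $L_\mu$ is a differential operator whose principal symbol in
$(\xi,\mu)$ is $e^{\pm i\theta}\widetilde a\,(\xi+i\mu\varphi')^N$. If $\delta$ is small enough,
there is $c>0$ such that
\[
\re\big(e^{\pm i\theta}\widetilde a\,(\xi+i\mu\varphi')^N\big)
+(1+\varepsilon)(\sin\theta)^{1-N}\mu^N\ge c\,(\xi^2+\mu^2)^m .
\]
Indeed, both sides are homogeneous. When $\widetilde a=1$, the left side is positive on the unit
circle: by Lemma \ref{symbol} if $\mu\neq0$, and because $\cos\theta>0$ if $\mu=0$. The G{\aa}rding
inequality with a large parameter now gives, uniformly in $(\sigma,s)$ and for $\mu\ge\mu_0$,
\[
\re\langle L_\mu U,U\rangle_{L^2(\T)}\ge-(1+\varepsilon)(\sin\theta)^{1-N}\mu^N\|U\|_{L^2(\T)}^2 .
\]
Also $U|_{s=0}=h(\sigma,\cdot)$ does not depend on $\mu$. Put $\mu=R\sin\theta$ and note that
$s\sin\theta=|\im t|$. The Gr\"onwall lemma yields
\[
\|V\|_{L^2(B)}\le C\exp\big((1+\varepsilon)|\im t|R^N-Rd\sin\theta\big).
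\]
Since $V$ is bounded, this holds for all $R\ge0$ after increasing $C$. All $x$-derivatives of $V$ are
bounded as well, so interpolation gives $\|V\|_{C^j(B)}\le C_j\|V\|_{L^2(B)}^{1-\varepsilon}$. We obtain
\begin{equation}\label{dbar}
\|\bar\partial\widetilde w(t,\cdot)\|_{C^j(B)}\le C_j\exp\big(|\im t|R^N-rR\big)
\qquad\text{for all }R\ge0 .
\end{equation}

\step{4}{the Cauchy formula}
Estimate \eqref{dbar} says that $\widetilde w$ is a pseudoanalytic extension in the sense of
Dyn'kin \cite{Dy}. Let $\Theta\in C_c^\infty(\C)$ have small support and equal $1$ near $0$. By
\eqref{dbar}, $\bar\partial\widetilde w$ vanishes to infinite order on the real axis. So we may
differentiate the Cauchy--Pompeiu formula at a real point $t_0$ near $0$:
\[
\partial_t^kw(t_0,\cdot)=-\frac{k!}{\pi}\int_\C
\frac{\bar\partial(\Theta\widetilde w)(t,\cdot)}{(t-t_0)^{k+1}}\,dA(t).
\]
The term containing $\bar\partial\Theta$ is $O(C^kk!)$ in $C^j(B)$. In the other term, we use that
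$|t-t_0|^{-1}$ is locally integrable and that $|t-t_0|\ge\eta:=|\im t|$. Choose $R$ such that
$N\eta R^{N-1}=r$. Then
\[
\eta^{-k}e^{\eta R^N-rR}=\Big(\frac Nr\Big)^kR^{(N-1)k}e^{-\frac{N-1}NrR}
\le\Big(\frac Nr\Big)^k\Big(\frac{Nk}{er}\Big)^{(N-1)k}.
\]
By the Stirling formula, $k!$ times the right side is at most $C(Nk)!\,r^{-Nk}$. This proves
Theorem \ref{gevrey}.\qed

\section{Proof of Theorems \ref{main} and \ref{holo}}\label{s4}

\begin{proof}[Proof of (i)$\Rightarrow$(ii) in Theorem \ref{main}]
Let $x_0\in I$ and $0<r<d_g(x_0)\sin\theta$. Apply Theorem \ref{gevrey} on a large enough segment
$J\subset I$. Since $\partial_t^ky(0,\cdot)=g_k$, Lemma \ref{borel}(a) shows that $\B g$ extends to
$B\times P_r$ for some open interval $B\ni x_0$. These extensions agree by analytic continuation in
$z$, and their domains cover $\Sigma_g(I)$.
\end{proof}

For the converse we assume \eqref{norm} and reverse time. We thus have to solve the backward problem
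\begin{equation}\label{back}
\partial_ty=-F(x,j^Ny)\quad(0\le t\le h),\qquad y(0,\cdot)=g,
\end{equation}
for some $h>0$. Its principal part at $t=0$ is $\partial_t-A$, where $A=(-1)^m\partial_x^N$.

\paragraph{A right inverse of $\partial_t-A$.}
For $\re p>0$, the characteristic roots of $p-A$ are
\[
\zeta_\nu=ie^{2i\pi\nu/N}p^{1/N},\qquad 0\le\nu<N,\qquad|\arg p^{1/N}|<\theta .
\]
The real parts of $\zeta_0$ and $\zeta_m$ change sign with $\im p$. This is why the backward problem
is ill-posed with conditions at the ends, and we will integrate these two modes from other points.
Fix $\ell>0$ and $\theta'\in(\theta,2\theta)$. We use a compact set $K$, a weight $\rho\ge0$ on $K$ and
base points $x_\nu\in K$, in one of two configurations.
\begin{enumerate}
\item[(A)] $K=[-\ell,\ell]$, \ $\rho(x)=(\ell-|x|)\sin\theta'$, \ $x_0=x_m=0$.
\item[(B)] $K$ is the closed rhombus with vertices $\pm\ell$, $\pm i\ell\tan\theta'$, \ $\rho=0$, \
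$x_m=-x_0=i\ell\tan\theta'$.
\end{enumerate}
In both, $x_\nu=-\ell$ for $0<\nu<m$ and $x_\nu=\ell$ for $m<\nu<N$. Functions of $x\in K$ are
understood to be continuous, and in case (B) holomorphic in the interior of $K$.

\begin{lemma}\label{geom}
There is $c_0>0$ such that, for all $\nu$, $\re p>0$, $x\in K$ and $x'\in[x_\nu,x]$,
\[
\re\big(\zeta_\nu(x-x')\big)+\big(\rho(x)-\rho(x')\big)|p|^{1/N}\le-c_0|p|^{1/N}|x-x'| .
\]
\end{lemma}

\begin{proof}
By the symmetry $x\mapsto-x$, we may assume $\nu<m$. Write $\zeta_\nu=i|p|^{1/N}e^{i\phi}$. Then
$|\phi|<\theta$ if $\nu=0$, and $3\theta<\phi<\pi-3\theta$ otherwise. The second case occurs only for
$N\ge4$, when $3\theta<\pi/2$.

In case (A), if $\nu=0$, then $|\re\zeta_0|\le|p|^{1/N}\sin\theta$ and
$\rho(x)-\rho(x')=-|x-x'|\sin\theta'$. If $\nu>0$, then $x\ge x'$,
$\re\zeta_\nu\le-|p|^{1/N}\sin3\theta$ and $\rho(x)-\rho(x')\le|x-x'|\sin\theta'$. In case (B),
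$\arg(x-x')$ lies in $[\theta',\pi-\theta']$ if $\nu=0$ and in $[-\theta',\theta']$ otherwise. So
$\phi+\arg(x-x')$ stays in a compact subset of $(0,\pi)$. The inequality follows in each case.
\end{proof}

For $\lambda\ge1$, let $X_\lambda$ be the Banach space of the inverse Laplace transforms $f(t,x)$ of
functions $\Lap f$, continuous on $\{\re p\ge\lambda\}\times K$ and holomorphic for $\re p>\lambda$,
such that
\[
\|f\|_\lambda=\sup_{\re p\ge\lambda,\ x\in K}|p|^2e^{\rho(x)|p|^{1/N}}|\Lap f(p,x)|<\infty .
\]
Its elements are continuous and vanish for $t\le0$. Define $Sf$ by
\[
\Lap(Sf)=-\frac1{Np}\sum_\nu\zeta_\nu v_\nu,\qquad
v_\nu(p,x)=\int_{x_\nu}^xe^{\zeta_\nu(x-x')}\Lap f(p,x')\,dx'.
\]
We have $\partial_xv_\nu=\zeta_\nu v_\nu+\Lap f$ and $\sum_\nu\zeta_\nu^j=0$ for $0<j<N$. Therefore
$\partial_x^j\Lap(Sf)=-\frac1{Np}\sum_\nu\zeta_\nu^{j+1}v_\nu$ for $j<N$, and one more differentiation
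gives $(p-A)\Lap(Sf)=\Lap f$. By Lemma \ref{geom},
$|p|^2e^{\rho(x)|p|^{1/N}}|v_\nu|\le c_0^{-1}|p|^{-1/N}\|f\|_\lambda$. Hence $\partial_tSf\in X_\lambda$ and
\begin{equation}\label{S}
(\partial_t-A)Sf=f,\qquad
\|\partial_x^jSf\|_\lambda\le C_0\lambda^{\frac jN-1}\|f\|_\lambda\quad(0\le j\le N),
\end{equation}
with $C_0$ independent of $\lambda$. The gain of all $N$ derivatives will allow us to treat fully
nonlinear equations.

\paragraph{Multipliers.}
For a continuous function $c(t,x)$ with compact support in $\R\times K$, let
\[
[c]=\sup_{\tau\in\R,\ x\in K}(1+\tau^2)e^{\rho(x)|\tau|^{1/N}}|\widehat c(\tau,x)| .
\]
Localizing $c$ to a short time interval does not make $[c]$ small. However, the weight disappears
from the multiplier norm when $\lambda$ is large.

\begin{lemma}\label{mult}
Let $[c]<\infty$, and let $\chi$ be a cutoff.
\begin{enumerate}
\item[(a)] $\|cf\|_\lambda\le C[c]\,\|f\|_\lambda$, with an absolute constant $C$.
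\item[(b)] $\displaystyle\limsup_{\lambda\to\infty}\ \sup_{\|f\|_\lambda\le1}\|cf\|_\lambda
\le\sup_{x\in K}\|\widehat c(\cdot,x)\|_{L^1}$.
\item[(c)] $[\chi f]\le C_{\lambda,\chi}\|f\|_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Lap(cf)(p)=\frac1{2\pi}\int\widehat c(\tau)\Lap f(p-i\tau)\,d\tau$. So the multiplier norm
is at most the supremum in $p$ and $x$ of
\[
\int_\R|\widehat c(\tau,x)|\,\frac{|p|^2}{|p-i\tau|^2}\,
e^{\rho(x)\left(|p|^{1/N}-|p-i\tau|^{1/N}\right)}\,d\tau .
\]
The exponential is at most $e^{\rho(x)|\tau|^{1/N}}$. Separating $|\tau|\le|p|/2$ from $|\tau|>|p|/2$,
we see that for any $L\ge0$ the region $|\tau|\ge L$ contributes at most
\[
[c]\int_{|\tau|\ge L}\frac{|p|^2\,d\tau}{(1+\tau^2)|p-i\tau|^2}
\le4[c]\Big(\int_{|\tau|\ge L}\frac{d\tau}{1+\tau^2}+\frac\pi\lambda\Big).
\]
Taking $L=0$ proves (a). On $|\tau|\le L$, the factor multiplying $|\widehat c|$ tends uniformly to $1$
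as $\lambda\to\infty$. Letting then $L\to\infty$ proves (b). Finally,
$\widehat{\chi f}(\tau)=\Lap(\chi e^{\lambda t}f)(\lambda+i\tau)$. So
$[\chi f]\le\|\chi e^{\lambda t}f\|_\lambda$, and (c) follows from (a) and Lemma \ref{fourier}.
\end{proof}

\paragraph{From an approximate solution to a solution.}
We now assume that $g$ is defined near $K$, and in case (B) that $g$ and $F$ are holomorphic near $K$
and near the graph of $j^Ng$ over $K$ respectively. Then \eqref{norm} holds on $K$, by analytic
continuation in case (B). We call a function $f$ real if $\overline{f(t,\bar x)}=f(t,x)$.

\begin{prop}\label{correction}
Let $\widetilde y$ be a smooth real function on $[-1,1]\times K$, with $\widetilde y(0,\cdot)=g$, such
that for some $\varepsilon>0$
\begin{equation}\label{approx}
\sup_{x\in K}\ \max_{j\le N}\ |\partial_x^j\widetilde y(\cdot,x)|_{\rho(x)+2\varepsilon}<\infty .
\end{equation}
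Assume that the error $\mathcal E=-\partial_t\widetilde y-F(x,j^N\widetilde y)$ vanishes to infinite order
at $t=0$ in case (A), and is $O(t^2)$ in case (B). Then, for some $h>0$, problem \eqref{back} has a
real $C^\infty$ solution on $[0,h]\times(-\ell,\ell)$.
\end{prop}

\begin{proof}
Choose $\gamma>0$ such that $F(x,\cdot)$ is holomorphic and bounded, uniformly in $x\in K$, on the
polydisc of radius $3\gamma$ centered at $j^Ng(x)$. We restrict $t$ to an interval $E$ around $0$ on
which $j^N\widetilde y$ stays in the concentric polydisc of radius $\gamma$. Put $y=\widetilde y+v$ and
expand $F$ in its Taylor series at $j^N\widetilde y$. The equation becomes
\begin{equation}\label{veq}
(\partial_t-A)v=\mathcal E+\sum_{|\alpha|\ge1}c_\alpha(t,x)\,(j^Nv)^\alpha .
\end{equation}
Here $c_\alpha=-\partial_q^\alpha F(x,j^N\widetilde y)/\alpha!$, except for the coefficient of the linear
term $\partial_x^Nv$, which is $c_*=(-1)^m(a(x,j^N\widetilde y)-1)$. By \eqref{norm}, $c_*$ vanishes at
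$t=0$. We choose three parameters $\delta$, $\lambda$ and $h$, in this order.

\step{1}{choice of $\delta$}
Let $\chi(t)=\chi_0(t/\delta)$, where $\chi_0$ is a fixed cutoff. The function
$\chi_0(t)c_*(\delta t,x)$ is $O(\delta)$ in $C^2(\R)$, and the $L^1$ norm of the Fourier transform is
invariant under dilations. So we can fix $\delta$ such that $\chi$ is supported in $E$ and
\begin{equation}\label{small}
C_0\sup_{x\in K}\|\widehat{\chi c_*}(\cdot,x)\|_{L^1}\le\frac14 .
\end{equation}
The Cauchy estimates, \eqref{approx} and Lemma \ref{comp} give
$|c_\alpha(\cdot,x)|_{\rho(x)+2\varepsilon}\le C^{|\alpha|}$. By Lemma \ref{fourier}, with a larger $C$,
\begin{equation}\label{coeff}
[\chi c_\alpha]\le C^{|\alpha|}\qquad(|\alpha|\ge1).
\end{equation}

\step{2}{choice of $\lambda$}
For $f\in X_\lambda$, set
\[
Q_1f=\sum_{|\alpha|=1}\chi c_\alpha\,(j^NSf)^\alpha,\qquad
Q_2(f)=\sum_{|\alpha|\ge2}\chi^{|\alpha|}c_\alpha\,(j^NSf)^\alpha .
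\]
By \eqref{S}, \eqref{coeff} and Lemma \ref{mult}(a), the terms of $Q_1$ with fewer than $N$ derivatives
have norm $O(\lambda^{-1/N})$. For the remaining term we use \eqref{small} and Lemma \ref{mult}(b). We can
thus fix $\lambda$ such that $Q_1$ has norm at most $1/2$ on $X_\lambda$.

Each term of $Q_2$ is the product of $\chi c_\alpha$, of $|\alpha|-1$ factors $\chi\partial_x^jSf$, and of
one factor $\partial_x^jSf$. By Lemma \ref{mult}(a) and (c), it comes from an $|\alpha|$-linear map on
$X_\lambda$ of norm at most $C_\lambda^{|\alpha|}$. So $Q_2$ is analytic near $0$ in $X_\lambda$, and
vanishes there to second order.

\step{3}{choice of $h$}
Let $\mathcal E_+=\mathbf 1_{t>0}\,\chi\mathcal E$. For $\re p\ge1$, we have
\[
|\Lap\mathcal E_+(p,x)|\le C|p|^{-3}e^{-\rho(x)|p|^{1/N}} .
\]
In case (B), this follows from three integrations by parts. In case (A), \eqref{approx} bounds
$|\partial_t\widetilde y(\cdot,x)|_{\rho(x)+\varepsilon}$. Hence $|\mathcal E(\cdot,x)|_{\rho(x)+\varepsilon}$
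is bounded by Lemma \ref{comp}, and the second part of Lemma \ref{fourier} applies.

This source need not be small, but we only need it for small $t$. Set
$\mathcal E_h(t,x)=\mathcal E_+(t,x)-\mathcal E_+(t-h,x)$. Since $|1-e^{-hp}|\le h|p|$, we have
$\|\mathcal E_h\|_\lambda\le Ch$. For small $h$, the contraction principle therefore gives a solution of
\[
f=\mathcal E_h+Q_1f+Q_2(f)
\]
with $\|f\|_\lambda=O(h)$. The operator $S$ preserves real functions, because
$\overline{\zeta_\nu(\bar p)}=\zeta_{m-\nu}(p)$ and $\overline{x_\nu}=x_{m-\nu}$, with indices modulo $N$.
So $f$ and $v=Sf$ are real. If $h$ is small, then on $[0,h]\times K$ we have $\chi=1$,
$\mathcal E_h=\mathcal E$ and $|j^Nv|<\gamma$. Thus $v$ solves \eqref{veq} there, and $y=\widetilde y+v$
solves \eqref{back}.

It remains to check smoothness. In case (B), $y$ is $C^1$ in $t$ with values in the holomorphic
functions on the interior of $K$, and the equation shows by induction that it is $C^\infty$. In case (A),
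$\rho>0$ on $(-\ell,\ell)$, so $\partial_t^k\partial_x^jy$ is continuous there for all $k$ and all $j\le N$.
Since $a\ne0$, the equation locally expresses $\partial_x^Ny$ as a smooth function of
$x,y,\dots,\partial_x^{N-1}y$ and $\partial_ty$. Induction on $j$ completes the proof.
\end{proof}

We can now conclude.

\begin{proof}[Proof of (ii)$\Rightarrow$(i) in Theorem \ref{main}]
Let $J\subset I$ be a segment. After a translation, $J\subset(-\ell,\ell)$ and $K=[-\ell,\ell]\subset I$. On
$K$, the difference $d_g(x)-(\ell-|x|)$ is bounded below by a positive constant. So, in configuration (A)
with $\theta'$ close enough to $\theta$, there is $\varepsilon>0$ such that
$\rho+3\varepsilon<d_g\sin\theta$ on $K$. Cover $K$ by finitely many open intervals $B_i\Subset I$, with
numbers $r_i$ such that
\[
\rho+2\varepsilon\le r_i\ \text{ on }B_i\cap K,\qquad r_i<d_g\sin\theta\ \text{ on }\overline{B_i}.
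\]
By (ii), $\B g$ extends near $\overline{B_i}\times\overline{P_{r_i}}$. Lemma \ref{borel}(b) gives smooth
functions $y_i$ on $\R\times B_i$ such that $\partial_t^ky_i(0,\cdot)=g_k$ and
$|\partial_x^jy_i(\cdot,x)|_{r_i}\le C_j$. Let $(\psi_i)$ be a smooth partition of unity on $K$ subordinate
to $(B_i)$, and set
\[
\widetilde y(t,x)=\sum_i\psi_i(x)\re y_i(-t,x).
\]
This function satisfies \eqref{approx}. Its Taylor series at $t=0$ is the formal solution
$\sum_kg_k(-t)^k/k!$ of \eqref{back}, so the error vanishes to infinite order. Proposition
\ref{correction} gives a solution $y$ of \eqref{back}. Then $y(-t,x)$ solves \eqref{PE} on $[-h,0]\times J$
with final state $g$, the controls being its traces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holo}]
Increase $\ell$ slightly and take $\theta'$ close to $\theta$, so that the holomorphy assumptions hold on
the rhombus $K$ of configuration (B). The polynomial $\widetilde y=g-tg_1+\frac{t^2}2g_2$ is real, satisfies
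\eqref{approx}, and has error $O(t^2)$. We apply Proposition \ref{correction} and reverse time as above.
\end{proof}

\end{document}
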